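\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsthm,amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\OO}{\mathcal O}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\norm}{\operatorname{N}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Lie}{\operatorname{Lie}}
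\newcommand{\Res}{\operatorname{Res}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\trd}{\operatorname{trd}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\Ht}{\operatorname{ht}}
\newcommand{\rat}{\mathrm{rat}}

\begin{document}

\title[Supersingular primes over number fields]{The supersingular primes of elliptic curves and QM surfaces over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{11G05, 11G10, 11G18, 11G50}

\begin{abstract}
We prove that a non-CM elliptic curve, or a non-CM abelian surface with quaternionic multiplication, over any number field has supersingular reduction above only $O(x^{3/4})$ rational primes $p\le x$. For primes of residue degree greater than one the bound is $O(x^{2/3})$, provided that the variety is not isogenous to any of its other conjugates. Both bounds are unconditional, and polynomial in the degree and the height. They give a power saving in the count of non-ordinary primes of Weil restrictions, and a polynomial bound for the least rational prime above which all reductions are ordinary. Finally, we use Hilbert class polynomials to show that the exponent $3/4$ is optimal in the uniform version of Elkies' bound.
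\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By a theorem of Elkies (\cite{El91}), which also rests on contributions of Kaneko (\cite{Ka89}) and Murty, a non-CM elliptic curve over $\Q$ has $O(x^{3/4})$ supersingular primes $p \le x$. What happens over a number field $K$? It is customary to order the primes of $K$ by norm, so that those of residue degree greater than one can be ignored. But to know whether the Weil restriction $\Res_{K/\Q}E$ is ordinary at $p$, one has to look at every prime above $p$, and the primes should be ordered by residue characteristic. For example, the Legendre curve
\begin{equation}\label{eq:Legendre}
E_\lambda: \ v^2=u(u-1)(u-\lambda), \qquad \lambda\in \Q(i)-\{0,1\},
\end{equation}
has no good supersingular reduction at a split prime of $\Q(i)$, so the whole question is about the inert primes (see \cite{El89} for this phenomenon). The $j$-invariant at such a prime usually lies outside $\F_p$. Then one can only guarantee a non-scalar endomorphism of degree $O(p^{2/3})$ instead of $O(p^{1/2})$, and Elkies' argument gives the trivial bound $O(x)$. As far as we know, the only unconditional bounds available for such primes come from the effective Chebotarev theorem (\cite{Se81}, \cite{Hui}), and they save a power of $\log x$.

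The same difficulty appears for abelian surfaces with quaternionic multiplication, even if one orders by norm. In that case Wang (\cite[Theorem 1(3)]{Wang}) obtained the bound $O(x(\log\log x)^2/(\log x)^2)$. Our main result gives a power saving in both problems.

We treat the two cases together. In the first case, $g=1$, $\OO=\Z$ and $\Delta=1$. In the second case, $g=2$ and $\OO$ is a maximal order in an indefinite quaternion division algebra over $\Q$ of discriminant $\Delta$. An \emph{$\OO$-variety} over a field $k$ is an abelian variety $A/k$ of dimension $g$ with a ring homomorphism $\OO\to\End_k(A)$. So it is an elliptic curve or a QM surface. We call it \emph{non-CM} if $\End_\OO(A_{\bar k})=\Z$.

For an $\OO$-variety $A$ over a number field $K$, a prime $\fp$ of $K$ is called supersingular if $A$ has potentially good reduction at $\fp$ and the reduction $\bar A/\Fb_p$ is supersingular. Let
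$$
\pi_A(x)=\#\{\fp \hbox{ supersingular}:\ \fp \hbox{ lies above a rational prime } p\le x\}.
$$
Among these primes, let $\pi_A^{>1}(x)$ count those of residue degree greater than one. Let $\pi_A^{\rat}(x)$ count those for which the $\OO$-variety $\bar A$ is isomorphic to its Frobenius conjugate $\bar A^{(p)}$. For an elliptic curve the last condition means $j(\bar A)\in\F_p$. Finally, $h_F$ is the stable Faltings height.

\begin{theorem}\label{maintheorem}
Let $A$ be a non-CM elliptic curve or QM surface over a number field $K\subset\Qb$ of degree $d$, and let $h=\max(1,h_F(A))$. Then the following hold for all $x\ge 2$, with implied constants which are absolute for elliptic curves and depend only on $\OO$ for QM surfaces.
\begin{enumerate}
\item One has
$$
\pi_A(x)\ll d^2x^{3/4}\left(1+\frac{h}{\log x}\right).
$$
\item One has
$$
\pi^{\rat}_A(x)\ll d\,x^{3/4}\left(1+\frac{h}{\log x}\right).
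$$
\item When $A^\tau$ is not $\Qb$-isogenous to $A$ for any embedding $\tau:K\to\Qb$ other than the inclusion,
$$
\pi_A^{>1}(x)\ll d^2x^{2/3}\left(1+\frac{h}{\log x}\right).
$$
\end{enumerate}
\end{theorem}

For elliptic curves, (2) is a uniform version of Elkies' theorem. The new assertions are (1), (3), and the case of QM surfaces. For a fixed curve over $\Q$, Lang and Trotter (\cite{LT76}) predict the order $\sqrt x/\log x$, and we do not improve on Elkies' bound in that case. In fact, our second result shows that no improvement of the exponent can be linear in the degree and the height.

\begin{theorem}\label{theo:sharp}
Let $\epsilon>0$. For every sufficiently large $x$ there is a non-CM elliptic curve $E$ over a number field, both depending on $x$, such that
$$
\pi_E^{\rat}(x)\ge d\,h\,x^{3/4-\epsilon}.
$$
Here $d$ is the degree of the field and $h=\max(1,h_F(E))$.
\end{theorem}

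Theorem \ref{maintheorem} has the following consequences.

\begin{corollary}\label{cor:AV}
Let $J$ be an abelian variety over a number field.
\begin{enumerate}
\item When some simple isogeny factor of $J_{\Qb}$ is a non-CM elliptic curve or a QM surface, only $O_J(x^{3/4})$ primes $p\le x$ lie below a supersingular prime of $J$.
\item When every simple isogeny factor is of this kind, $J$ is ordinary at all primes above $p$ for all but $O_J(x^{3/4})$ primes $p\le x$. This applies to $\Res_{K/\Q}E$ for every non-CM elliptic curve $E/K$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:newform}
Let $f=\sum a_nq^n$ be a non-CM newform of weight $2$, level $N$ and character $\chi$, with $a_p^2/\chi(p)\in\Q$ for all $p\nmid N$. Then $a_p=0$ for only $O_f(x^{3/4})$ primes $p\le x$.
\end{corollary}

\begin{corollary}\label{cor:Legendre}
Assume that the curve $E_\lambda$ in (\ref{eq:Legendre}) is non-CM and is not $\Qb$-isogenous to $E_{\bar\lambda}$. Then $\pi_{E_\lambda}(x)=O_\lambda(x^{2/3})$. This holds for example for $\lambda=2+i$.
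\end{corollary}

\begin{corollary}\label{cor:least}
Let $A$, $d$ and $h$ be as in Theorem \ref{maintheorem}. Then there is a rational prime
$$
p\ll_{\OO} d^8(h+\log 2d)^4
$$
such that $A$ has potentially good ordinary reduction at every prime of $K$ above $p$.
\end{corollary}

The idea of the proof of Theorem \ref{maintheorem} is to compare $A$ with its Galois conjugates. At every prime, some conjugate $A^\tau$ reduces to $\bar A^{(p)}$. When the prime is supersingular, there are many isogenies of small degree from $\bar A^{(p)}$ to $\bar A$. So the prime divides many differences between the moduli point of $A$ and Hecke translates of $A^\tau$, and the product formula limits the number of such primes. The small isogenies come from a lattice of rank three. For elliptic curves, the existence of one such isogeny, of degree at most $(p/2)^{1/3}$, is a recent theorem of Aubry, Oyono and Vincent (\cite{AOV}; see \cite{KP} for principally polarized surfaces). Proposition \ref{prop:isogenies} below is a counting version of their theorem which also covers QM surfaces. The study of primes dividing differences of modular values through lattices of isogenies goes back to Gross and Zagier (\cite{GZ85}), and Charles (\cite{Ch18}) combined it with heights of Hecke orbits to produce isogenous reductions.

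In Section \ref{sect:Hecke}, we collect what we need about $\OO$-varieties and their Hecke translates. In Section \ref{sect:Frobenius}, we count the isogenies from $\bar A^{(p)}$ to $\bar A$. Theorem \ref{maintheorem} and its corollaries are proved in Section \ref{sect:Proofs}, and Theorem \ref{theo:sharp} in Section \ref{sect:Sharp}.

\section{Hecke translates and their heights}\label{sect:Hecke}

\subsection{Brief review of $\OO$-varieties}

In Sections \ref{sect:Hecke}--\ref{sect:Proofs}, implied constants depend only on $\OO$ unless otherwise indicated. Homomorphisms of $\OO$-varieties commute with $\OO$. We write $\Ht$ for the absolute logarithmic Weil height on projective space. We use the following standard facts. For QM surfaces see \cite{Bu97} and \cite[Chapter 3]{KRY}.

\begin{enumerate}
\item[(F1)] The $\OO$-varieties have a coarse moduli scheme over $\Z[1/\Delta]$. It is the $j$-line for $g=1$ and a projective curve for $g=2$. We fix an embedding into some $\PP^r$ over $\Z[1/\Delta]$, and write $m(A)$ for the moduli point. For $g=1$ we take $m(A)=(j(A):1)$. If $A/\Qb$ has good reduction $\bar A$ at a place $v\nmid\Delta$, then $m(A)$ reduces to $m(\bar A)$.

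\item[(F2)] A QM surface over a number field has potentially good reduction everywhere. If an $\OO$-variety $A/K$ has potentially good reduction $\bar A$ at $v|p$, the inertia group at $v$ acts on the prime-to-$p$ torsion of $A$ through a homomorphism to $\Aut_\OO(\bar A)$ (\cite[proof of Theorem 2]{ST68}).

\item[(F3)] Let $p\nmid \Delta$. An $\OO$-variety $\bar A/\Fb_p$ is ordinary or supersingular. In the second case $\End_\OO(\bar A)$ is a maximal order in the definite quaternion algebra over $\Q$ of discriminant $p\Delta$ (\cite{De41}, \cite{Ri89}; see also \cite[Proposition 4.9]{FG}). In particular $|\Aut_\OO(\bar A)|\le 24$. An element $\alpha$ of this order has degree $\nrd(\alpha)^g$.

\item[(F4)] For every $\OO$-variety $A/\Qb$ and every finite subgroup $H$ of $A$, one has
$$
\Ht(m(A))\ll\max(1,h_F(A)), \qquad h_F(A/H)\le h_F(A)+\tfrac12\log|H|.
$$
The second inequality is due to Faltings (\cite{Fa83}). For $g=1$ the first is contained in \cite[Proposition 2.1]{Si86}, which also gives $\max(1,h_F(A))\ll 1+\Ht(j(A))$. For $g=2$ it follows from Faltings' comparison of $h_F$ with a Weil height on the Siegel moduli space $\mathcal A_2$, since the Shimura curve has a finite map to $\mathcal A_2$.
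\end{enumerate}

\subsection{Two lemmas}

For an $\OO$-variety $A'$ over an algebraically closed field $k$ and a real number $X\ge1$, let $\mathcal H(A',X)$ be the set of $\OO$-stable subgroups of $A'(k)$ whose order is $n^g$ for some integer $n\le X$. For $H$ in this set, $A'/H$ is again an $\OO$-variety.

\begin{lemma}\label{lem:Hecke}
Let $A$ and $A'$ be $\OO$-varieties over $\Qb$, with $A$ non-CM. Then
\begin{enumerate}
\item $|\mathcal H(A',X)|\le X^2$.
\item $\Ht(m(A'/H))\ll \max(1,h_F(A'))+\log X$ for all $H\in\mathcal H(A',X)$.
\item At most $\sqrt X$ subgroups $H\in\mathcal H(A',X)$ satisfy $A'/H\cong A$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $g=1$ there are $\sigma_1(n)$ subgroups of order $n$. For $g=2$, the Tate module $T_\ell A'$ is free of rank one over $\OO\otimes\Z_\ell$. So the number of $\OO$-stable subgroups of order $\ell^{2k}$ is $\sigma_1(\ell^k)$ when $\ell\nmid\Delta$, by Morita equivalence, and is $1$ when $\ell|\Delta$. In both cases
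$$
|\mathcal H(A',X)|\le\sum_{n\le X}\sigma_1(n)=\sum_{a\le X}a\lfloor X/a\rfloor\le X^2.
$$
Claim (2) is immediate from (F4).

For (3), we may assume that there is an isogeny $A'\to A$. Since $\End_\OO(A)=\Z$, one then has $\Hom_\OO(A',A)=\Z\psi_0$ for an isogeny $\psi_0$. If $A'/H\cong A$, then $H=\ker(k\psi_0)$ for an integer $k\ge1$, and $k^{2g}\le|H|\le X^g$.
\end{proof}

The second lemma is the usual Liouville inequality.

\begin{lemma}\label{lem:Liouville}
Let $L$ be a number field and let $P\ne P'$ be points of $\PP^r(L)$. Let $S$ be the set of primes of $L$ at which they have the same reduction. Then
$$
\sum_{\fQ\in S}\log\norm(\fQ)\le [L:\Q]\left(\Ht(P)+\Ht(P')+\log2\right).
$$
\end{lemma}

\begin{proof}
Choose homogeneous coordinates and a non-zero minor $\delta=P_iP'_k-P_kP'_i$. For a place $w$ of $L$, the ratio $|\delta|_w/(\max_l|P_l|_w\max_l|P'_l|_w)$ is at most $2$ when $w$ is archimedean and at most $1$ otherwise. For $w\in S$ it is at most the absolute value of a uniformizer. Now apply the product formula to $\delta$.
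\end{proof}

\section{Isogenies from the Frobenius conjugate}\label{sect:Frobenius}

In this section $p\nmid\Delta$, and $\bar A$ is a supersingular $\OO$-variety over $\Fb_p$. Put $R=\End_\OO(\bar A)$ and
$$
\fP=\{\alpha\in R:\ p\,|\nrd(\alpha)\},\qquad \Lambda=\{\alpha\in\fP:\ \trd(\alpha)=0\}.
$$
By (F3), $R\otimes\Z_p$ is the maximal order of a division algebra. Hence $\fP$ is a two-sided ideal of index $p^2$ in $R$, and $\trd(\fP)\subset p\Z$. We give $R\otimes\R$ the Euclidean norm
$$
\|\alpha\|^2=\nrd(\alpha)/p.
$$

\begin{lemma}\label{lem:lattice}
The lattice $\Lambda$ has rank $3$ and covolume at most $\frac12\Delta\sqrt p$. For every $X>0$,
$$
\#\{\alpha\in\Lambda:\ \|\alpha\|^2\le X\}>\frac{X^{3/2}}{\Delta\sqrt p}.
$$
\end{lemma}

\begin{proof}
The Gram determinant of the form $\trd(\alpha\bar\beta)$ on $R$ is $(p\Delta)^2$, and our inner product is $\trd(\alpha\bar\beta)/2p$. So
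$$
\covol(\fP)=p^2\cdot\frac{p\Delta}{(2p)^2}=\frac{p\Delta}4.
$$
The element $p\in\fP$ has length $\sqrt p$ and is orthogonal to $\Lambda$. The sublattice $\Z p\oplus\Lambda$ consists of the elements of $\fP$ with trace in $2p\Z$, and so has index at most $2$. Therefore $\sqrt p\,\covol(\Lambda)\le p\Delta/2$, which is the first claim.

The ball of radius $\frac12\sqrt X$ in $\Lambda\otimes\R$ has volume $\frac\pi6X^{3/2}$. By averaging, some translate of $\Lambda$ meets it in at least
$$
\frac{\pi X^{3/2}}{6\covol(\Lambda)}\ge\frac\pi3\cdot\frac{X^{3/2}}{\Delta\sqrt p}
$$
points. Subtracting one of these points from all of them gives the second claim.
\end{proof}

\begin{lemma}\label{lem:factor}
Let $F:\bar A\to\bar A^{(p)}$ be the relative Frobenius. Every non-zero $\alpha\in\fP$ can be written as $\alpha=\psi_\alpha\circ F$, where $\psi_\alpha:\bar A^{(p)}\to\bar A$ is an isogeny of $\OO$-varieties of degree $\|\alpha\|^{2g}$.
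\end{lemma}

\begin{proof}
The space $\Lie(\bar A)$ has dimension $g$ and is a module over $\OO\otimes\Fb_p\cong M_g(\Fb_p)$. So $R$ acts on it by scalars. Since
$$
\alpha^2=\trd(\alpha)\alpha-\nrd(\alpha)\in pR,
$$
the scalar attached to $\alpha$ is $0$. A homomorphism with zero differential kills the kernel of Frobenius, so $\alpha=\psi_\alpha\circ F$ for a unique $\psi_\alpha$. This map commutes with $\OO$ because $\alpha$ and $F$ do. Its degree is $\nrd(\alpha)^g/p^g$.
\end{proof}

\begin{proposition}\label{prop:isogenies}
For $1\le X<p$, one has
$$
\#\{\bar H\in\mathcal H(\bar A^{(p)},X):\ \bar A^{(p)}/\bar H\cong\bar A\}>\frac1{24}\left(\frac{X^{3/2}}{\Delta\sqrt p}-1\right).
$$
\end{proposition}

\begin{proof}
Let $0\ne\alpha\in\Lambda$ with $\|\alpha\|^2\le X$. The integer $\|\alpha\|^2$ is less than $p$, so $\psi_\alpha$ is separable, and its kernel belongs to the set in question. If $\psi_\alpha$ and $\psi_\beta$ have the same kernel, then $\beta=u\alpha$ for some $u\in\Aut_\OO(\bar A)$. So each kernel occurs at most $24$ times. The proposition now follows from Lemma \ref{lem:lattice}.
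\end{proof}

\section{The counting argument and proofs of the upper bounds}\label{sect:Proofs}

\subsection{Pairs of $\OO$-varieties}

Let $A$ and $A'$ be $\OO$-varieties over a number field $K'\subset\Qb$. Let $\fq$ be a prime of $K'$ above $p\nmid\Delta$, and let $v|\fq$ be a place of $\Qb$. We say that $\fq$ \emph{links} $A$ to $A'$ if both have potentially good reduction at $\fq$, and their reductions at $v$ satisfy
$$
\bar A \hbox{ is supersingular}, \qquad \bar A'\cong\bar A^{(p)}.
$$
This does not depend on $v$, since $\Gal(\Qb/K')$ permutes the places above $\fq$ transitively.

\begin{proposition}\label{prop:pair}
Assume that $A$ is non-CM, and let $h\ge\max(1,h_F(A),h_F(A'))$. Put
$$
\theta=\begin{cases}
3/4&\hbox{if $A$ and $A'$ are isogenous $\OO$-varieties over $\Qb$},\\
2/3&\hbox{otherwise}.
\end{cases}
$$
Then for $x\ge2$, the number of primes of $K'$ of residue characteristic at most $x$ which link $A$ to $A'$ is
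$$
\ll [K':\Q]\,x^\theta\left(1+\frac h{\log x}\right).
$$
\end{proposition}

\begin{proof}
Let $y\ge10^4\Delta^2$, and let $S$ be the set of linking primes with residue characteristic in $(y/2,y]$. Define
$$
(X,\rho)=\begin{cases}
\left(49\Delta\sqrt y,\ (49\Delta\sqrt y)^{1/2}\right)&\hbox{if }\theta=3/4,\\
\left((\Delta\sqrt y)^{2/3},\ 1\right)&\hbox{if }\theta=2/3.
\end{cases}
$$
In both cases $1\le X<y/2$ and $X^2/\rho\ll y^\theta$. Let
$$
\mathcal H^*=\{H\in\mathcal H(A'_{\Qb},X):\ A'/H\not\cong A\hbox{ over }\Qb\}.
$$
Let $L$ be the field generated over $K'$ by the points of all the subgroups in $\mathcal H(A'_{\Qb},X)$. It is a finite Galois extension of $K'$, and all the points $m(A'/H)$ are defined over $L$.

Take $\fq\in S$ above $p$. As $p>X$, the field $L$ is generated by torsion points of order prime to $p$. By (F2) and (F3), the ramification index of $\fq$ in $L$ is at most $24$. Hence
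\begin{equation}\label{eq:ramification}
\sum_{\fQ|\fq}\log\norm(\fQ)\ge\frac{[L:K']}{24}\log\frac y2,
\end{equation}
where $\fQ$ runs through the primes of $L$ above $\fq$.

We claim that for every such $\fQ$,
\begin{equation}\label{eq:many}
\#\{H\in\mathcal H^*:\ m(A'/H)\equiv m(A)\pmod{\fQ}\}\ge\rho.
\end{equation}
Choose a place $v|\fQ$ of $\Qb$. Reduction at $v$ is an $\OO$-equivariant isomorphism from the prime-to-$p$ torsion of $A'$ to that of $\bar A'\cong\bar A^{(p)}$. So each subgroup $\bar H$ counted in Proposition \ref{prop:isogenies} is the reduction of a unique $H\in\mathcal H(A'_{\Qb},X)$. The quotient $A'/H$ reduces to $\bar A'/\bar H\cong\bar A$, and so $m(A'/H)\equiv m(A)\pmod\fQ$ by (F1).

When $\theta=2/3$, one has $X^{3/2}\ge\Delta\sqrt p$. So there is at least one such $H$, and it lies in $\mathcal H^*$ because $A$ and $A'$ are not isogenous. When $\theta=3/4$, the number of such $H$ is greater than
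$$
\frac1{24}(49\sqrt X-1)\ge2\sqrt X.
$$
By Lemma \ref{lem:Hecke}(3), at least $\sqrt X=\rho$ of them lie in $\mathcal H^*$. This proves (\ref{eq:many}).

For $H\in\mathcal H^*$, the points $m(A'/H)$ and $m(A)$ are distinct. We apply Lemma \ref{lem:Liouville} to them and sum over $H$. Using (\ref{eq:ramification}), (\ref{eq:many}), (F4) and Lemma \ref{lem:Hecke}, we obtain
\begin{align*}
\rho\,|S|\,\frac{[L:K']}{24}\log\frac y2
&\le[L:\Q]\sum_{H\in\mathcal H^*}\left(\Ht(m(A'/H))+\Ht(m(A))+\log2\right)
\\
&\ll[L:\Q]\,X^2(h+\log y).
\end{align*}
Therefore
$$
|S|\ll[K':\Q]\,y^\theta\left(1+\frac h{\log y}\right).
$$
Sum this over those $y=x,x/2,x/4,\dots$ which are at least $10^4\Delta^2$. The remaining primes have residue characteristic below $10^4\Delta^2$, and there are $O([K':\Q])$ of them. This proves the proposition.
\end{proof}

\subsection{Proofs of Theorem \ref{maintheorem} and its corollaries}\mbox{}

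\medskip
{\bf Proof of Theorem \ref{maintheorem}}: There are $O(d)$ primes of $K$ dividing $\Delta$, and we discard them. Claim (2) is then Proposition \ref{prop:pair} with $K'=K$ and $A'=A$.

For (1) and (3), let $T$ be a set of representatives for the orbits of $\Gal(\Qb/K)$ on the $d$ embeddings $K\to\Qb$. For $\tau\in T$ put $K_\tau=K\cdot\tau(K)$. The orbit of $\tau$ has $[K_\tau:K]$ elements, so
\begin{equation}\label{eq:orbits}
\sum_{\tau\in T}[K_\tau:\Q]=d^2.
\end{equation}

Let $\fp\nmid\Delta$ be a supersingular prime of $A$ above $p$. Choose a place $v|\fp$ of $\Qb$, and an element $\sigma\in\Gal(\Qb/\Q)$ which fixes $v$ and induces $a\mapsto a^p$ on its residue field. For $\gamma\in\Gal(\Qb/K)$, replacing $(v,\sigma)$ by $(\gamma v,\gamma\sigma\gamma^{-1})$ replaces $\sigma|_K$ by $\gamma\circ\sigma|_K$. So we may assume that $\tau=\sigma|_K$ belongs to $T$. Take an abelian scheme over the valuation ring of $v$ extending $A_{\Qb}$. Its conjugate by $\sigma$ has generic fiber $A^\tau_{\Qb}$ and special fiber $\bar A^{(p)}$. Hence the prime $\fq$ of $K_\tau$ below $v$ links $A$ to $A^\tau$.

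The pair $(\tau,\fq)$ determines $\fp$, and $h_F(A^\tau)=h_F(A)$. So (1) follows from Proposition \ref{prop:pair} and (\ref{eq:orbits}).

If $\tau$ is the inclusion, then $a^p=a$ on the residue field of $\fp$, and $\fp$ has degree one. So the primes of degree greater than one involve only the other embeddings. Under the assumption of (3), one has $\theta=2/3$ for each of these. This proves the theorem. \qed

\medskip
{\bf Proof of Corollary \ref{cor:AV}}: A simple abelian surface over $\Qb$ with quaternionic multiplication is isogenous to one with an action of a maximal order $\OO$. Its endomorphism algebra is $\OO\otimes\Q$, so it is non-CM in our sense. At a prime of good reduction, $J$ is supersingular (resp. ordinary) if and only if all of its simple factors have supersingular (resp. ordinary) reduction at a place above that prime. Now choose models of the relevant factors over a number field, and apply Theorem \ref{maintheorem}(1) and (F3). For the last assertion, $(\Res_{K/\Q}E)_{\Qb}$ is the product of the conjugates of $E$. \qed

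\medskip
{\bf Proof of Corollary \ref{cor:newform}}: Let $A_f/\Q$ be the abelian variety attached to $f$. By Ribet's description of its endomorphisms (\cite[Section 5]{Ri80}), $\End(A_{f,\Qb})\otimes\Q$ is a central simple algebra of index $t\le2$ over the field generated by the numbers $a_p^2/\chi(p)$, and the coefficient field of $f$ is a maximal subfield. In our case the center is $\Q$, so the algebra has dimension $(\dim A_f)^2$. It follows that $A_{f,\Qb}$ is isogenous to a power of a simple abelian variety of dimension $t$. This is a non-CM elliptic curve for $t=1$ and a QM surface for $t=2$. If $p\nmid N$ and $a_p=0$, the square of each Frobenius eigenvalue of $A_f$ at $p$ is $p$ times a root of unity, and $A_f$ is supersingular at $p$. Now apply Corollary \ref{cor:AV}(1). \qed

\medskip
{\bf Proof of Corollary \ref{cor:Legendre}}: Let $\fp$ be a prime of good reduction above $p\equiv1\pmod4$. The reduction has full $2$-torsion over $\F_p$. If it were supersingular it would have $p+1\equiv2\pmod4$ rational points, which is impossible. So all but finitely many supersingular primes have degree two, and Theorem \ref{maintheorem}(3) applies.

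For $\lambda=2+i$, the invariant $j(E_\lambda)=256(\lambda^2-\lambda+1)^3/\lambda^2(\lambda-1)^2$ has a pole at $(2+i)$ and is integral at $(2-i)$. So $E_\lambda$ is non-CM. Moreover $E_{\bar\lambda}$ has potentially good reduction at $(2+i)$ and $E_\lambda$ does not, so they are not isogenous. \qed

\medskip
{\bf Proof of Corollary \ref{cor:least}}: Suppose that no prime $p\le x$ has the required property, where $x\ge 2$. Then each $p\le x$ divides $\Delta$, or lies below a supersingular prime, or (for $g=1$) lies below a pole of $j(A)$. The sum of $\log p$ over the primes of the last kind is at most $d\Ht(j(A))\ll dh$. So Chebyshev's estimate and Theorem \ref{maintheorem}(1) give
$$
x\ll\sum_{p\le x}\log p\ll d^2x^{3/4}(h+\log x).
$$
This implies $x\ll d^8(h+\log2d)^4$. \qed

\section{The optimality of the exponent $3/4$}\label{sect:Sharp}

For a negative discriminant $-D$, let $H_D\in\Z[z]$ be the Hilbert class polynomial of the order of discriminant $-D$. These polynomials are monic, irreducible and pairwise distinct. We write $M$ for the Mahler measure. In this section implied constants may depend on a number $\eta>0$. We use the following known results.

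\begin{enumerate}
\item[(F5)] One has $D^{1/2-\eta}\ll\deg H_D\ll D^{1/2+\eta}$ and $\log M(H_D)\ll D^{1/2+\eta}$. The lower bound is Siegel's theorem, and the last bound is the standard estimate for singular moduli used in \cite{El91}.

\item[(F6)] The number of supersingular invariants in $\F_p$ is at least half of the class number of $\Q(\sqrt{-p})$ (\cite{De41}), and hence is $\gg p^{1/2-\eta}$.

\item[(F7)] If $p>D$ is inert in $\Q(\sqrt{-D})$, the number of roots of $H_D$ in $\F_p$ is either zero or the order of the $2$-torsion subgroup of the class group of discriminant $-D$ (\cite{CX}). By genus theory it is $O(D^\eta)$.
\end{enumerate}

Kaneko's theorem (\cite{Ka89}) gives one Hilbert class polynomial of small discriminant vanishing at a supersingular invariant in $\F_p$. We need two.

\begin{lemma}\label{lem:two}
Let $p\ge5$ and let $a\in\F_p$ be supersingular. There are discriminants $-D_1$ and $-D_2$ with $D_1<D_2$ and $D_1D_2\le16p$, such that for each $i$ with $D_i<p$, the prime $p$ is inert in $\Q(\sqrt{-D_i})$ and $H_{D_i}(a)=0$ in $\F_p$.
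\end{lemma}

\begin{proof}
Take a curve over $\F_p$ with invariant $a$, and use the notation of Section \ref{sect:Frobenius}. Its Frobenius endomorphism $F$ satisfies $F^2=-p$, so $F\in\Lambda$. By Lemmas \ref{lem:lattice} and \ref{lem:factor}, $\Lambda F^{-1}$ is a sublattice of $R$ of rank $3$ which contains $1$ and has covolume at most $\frac12\sqrt p$ for the form $\nrd$.

Give $R/\Z$ the quadratic form $D(\psi)=4\nrd(\psi)-\trd(\psi)^2$. This is $4$ times the reduced norm of the component of $\psi$ orthogonal to $1$. So the image of $\Lambda F^{-1}$ in $R/\Z$ has rank $2$ and covolume at most $2\sqrt p$, and the same holds for its saturation. Choose a reduced basis $\psi_1,\psi_2$ of the saturation with non-negative inner product. Then $D(\psi_1)D(\psi_2)\le\frac43\cdot4p$. Put $D_1=D(\psi_1)$ and $D_2=D(\psi_1+\psi_2)$. Then $D_1<D_2\le3D(\psi_2)$, so $D_1D_2\le16p$.

Both $\psi_1$ and $\psi_1+\psi_2$ are primitive in $R/\Z$. So they generate optimally embedded quadratic orders of discriminants $-D_1$ and $-D_2$. When $D_i<p$, the prime $p$ does not divide $D_i$. It cannot split in $\Q(\sqrt{-D_i})$, because $R\otimes\Q_p$ is a division algebra. Deuring's lifting theorem (\cite{De41}) gives $H_{D_i}(a)=0$.
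\end{proof}

{\bf Proof of Theorem \ref{theo:sharp}}: Let $\eta=\min(\epsilon/8,1/12)$, and let $x$ be large. Let $\Sigma$ be the set of pairs $(p,a)$ with $x/2<p\le x$ and $a\in\F_p$ supersingular. By (F6), applied with $\eta/2$,
$$
|\Sigma|\gg x^{3/2-\eta}.
$$
Attach $D_1<D_2$ to each pair by Lemma \ref{lem:two}. By (F7), the number of pairs with $D_1\le x^{1/2-3\eta}$ is $O(x\cdot x^{1/2-3\eta}\cdot x^\eta)=O(x^{3/2-2\eta})$. We discard these pairs. For the others,
$$
D_1<D_2\le Y, \qquad Y=16x^{1/2+3\eta}<x/2.
$$

Divide the discriminants $-D$ with $D\le Y$ into two classes, independently and uniformly at random. For a given pair, $-D_1$ and $-D_2$ are separated with probability $1/2$. So there is a division which separates them for a set $\Sigma'$ of pairs with $|\Sigma'|\gg x^{3/2-\eta}$. Let $G_1$ and $G_2$ be the products of the $H_D$ over the two classes. They are monic and have no common complex root, and
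\begin{equation}\label{eq:basepoints}
G_1(a)=G_2(a)=0\hbox{ in }\F_p\quad\hbox{for all }(p,a)\in\Sigma'.
\end{equation}
Let $n=\max(\deg G_1,\deg G_2)$. By (F5),
\begin{equation}\label{eq:size}
n+\log M(G_1)+\log M(G_2)\ll Y^{3/2+\eta}\ll x^{3/4+6\eta}.
\end{equation}

Next we choose a member $G_1+tG_2$ of the pencil, with $t$ a positive integer, which has no singular modulus as a root. If $H_D$ divides such a member, then $\deg H_D\le n$, and so $D\ll n^3$ by (F5). A given $H_D$ divides at most one member, as $G_1$ and $G_2$ have no common root. So there is a suitable $t$ with $t\ll n^3$. Write
$$
G_1+tG_2=c\prod_{i=1}^k f_i,
$$
where $c$ is a positive integer and the $f_i\in\Z[z]$ are non-constant, primitive and irreducible. Comparing leading coefficients gives $c\le t+1$. Hence only $O(1)$ primes in $(x/2,x]$ divide $c$. We remove the $O(x)$ pairs involving these primes from $\Sigma'$, and still have $|\Sigma'|\gg x^{3/2-\eta}$.

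Let $j_i$ be a root of $f_i$, and let $E_i$ be an elliptic curve over $\Q(j_i)$ with invariant $j_i$. It is non-CM. Put $d_i=\deg f_i$ and $h_i=\max(1,h_F(E_i))$. The sum of the absolute values of the coefficients of a polynomial $G$ of degree at most $n$ lies between $M(G)$ and $2^nM(G)$. So (F4) and (\ref{eq:size}) give
\begin{equation}\label{eq:total}
\sum_id_ih_i\ll\sum_id_i(1+\Ht(j_i))\le n+\log M(G_1+tG_2)\ll x^{3/4+6\eta}.
\end{equation}

Let $(p,a)\in\Sigma'$. By (\ref{eq:basepoints}), $a$ is a root of some $f_i$ modulo $p$. Since $f_i$ is primitive, it has an integral root in $\overline{\Q}_p$ which reduces to $a$. So there is a prime of $\Q(j_i)$ above $p$ at which $j_i$ is integral with residue $a$. This prime is counted by $\pi^{\rat}_{E_i}(x)$, and it determines the pair $(p,a)$. Therefore
$$
\sum_i\pi_{E_i}^{\rat}(x)\ge|\Sigma'|\gg x^{3/2-\eta}.
$$
Comparing with (\ref{eq:total}), we find an index $i$ with $\pi_{E_i}^{\rat}(x)\gg d_ih_ix^{3/4-7\eta}$. Since $7\eta<\epsilon$, this proves the theorem for all large $x$. \qed

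\begin{thebibliography}{KRY06}

\bibitem[AOV26]{AOV}
Y.~Aubry, R.~Oyono, and C.~Vincent.
\newblock Minimal degree of an isogeny between a supersingular elliptic curve and its conjugate.
\newblock arXiv:2607.14624, 2026.

\bibitem[Buz97]{Bu97}
K.~Buzzard.
\newblock Integral models of certain {S}himura curves.
\newblock {\em Duke Math. J.}, 87:591--612, 1997.

\bibitem[Cha18]{Ch18}
F.~Charles.
\newblock Exceptional isogenies between reductions of pairs of elliptic curves.
\newblock {\em Duke Math. J.}, 167:2039--2072, 2018.

\bibitem[CX22]{CX}
M.~Chen and J.~Xue.
\newblock On $\mathbb F_p$-roots of the {H}ilbert class polynomial modulo $p$.
\newblock {\em J. Math. (Wuhan)}, 42, 2022.

\bibitem[Deu41]{De41}
M.~Deuring.
\newblock Die {T}ypen der {M}ultiplikatorenringe elliptischer {F}unktionenk\"orper.
\newblock {\em Abh. Math. Sem. Hansischen Univ.}, 14:197--272, 1941.

\bibitem[Elk89]{El89}
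N.~D. Elkies.
\newblock Supersingular primes for elliptic curves over real number fields.
\newblock {\em Compositio Math.}, 72(2):165--172, 1989.

\bibitem[Elk91]{El91}
N.~D. Elkies.
\newblock Distribution of supersingular primes.
\newblock {\em Ast\'erisque}, 198--200:127--132, 1991.

\bibitem[Fal83]{Fa83}
G.~Faltings.
\newblock Endlichkeitss\"atze f\"ur abelsche {V}ariet\"aten \"uber {Z}ahlk\"orpern.
\newblock {\em Invent. Math.}, 73(3):349--366, 1983.

\bibitem[FG26]{FG}
Y.~Fam and A.~Ghitza.
\newblock Hecke structure of quaternionic modular forms mod $p$.
\newblock arXiv:2609.15495, 2026.

\bibitem[GZ85]{GZ85}
B.~H. Gross and D.~B. Zagier.
\newblock On singular moduli.
\newblock {\em J. Reine Angew. Math.}, 355:191--220, 1985.

\bibitem[Hui25]{Hui}
C.-Y. Hui.
\newblock On distribution of supersingular primes of abelian varieties and {K}3 surfaces.
\newblock arXiv:2504.08088, 2025.

\bibitem[Kan89]{Ka89}
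M.~Kaneko.
\newblock Supersingular $j$-invariants as singular moduli mod $p$.
\newblock {\em Osaka J. Math.}, 26:849--855, 1989.

\bibitem[KP26]{KP}
E.~K{\i}r{\i}ml{\i} and L.~L. Pham.
\newblock Small degree isogenies between conjugate principally polarized superspecial abelian surfaces.
\newblock arXiv:2609.17330, 2026.

\bibitem[KRY06]{KRY}
S.~S. Kudla, M.~Rapoport, and T.~Yang.
\newblock {\em Modular forms and special cycles on {S}himura curves}, volume 161 of {\em Annals of Mathematics Studies}.
\newblock Princeton University Press, 2006.

\bibitem[LT76]{LT76}
S.~Lang and H.~Trotter.
\newblock {\em Frobenius distributions in $\mathrm{GL}_2$-extensions}, volume 504 of {\em Lecture Notes in Mathematics}.
\newblock Springer, 1976.

\bibitem[Rib80]{Ri80}
K.~A. Ribet.
\newblock Twists of modular forms and endomorphisms of abelian varieties.
\newblock {\em Math. Ann.}, 253:43--62, 1980.

\bibitem[Rib89]{Ri89}
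K.~A. Ribet.
\newblock Bimodules and abelian surfaces.
\newblock In {\em Algebraic number theory}, volume 17 of {\em Adv. Stud. Pure Math.}, pages 359--407, 1989.

\bibitem[Ser81]{Se81}
J.-P. Serre.
\newblock Quelques applications du th\'eor\`eme de densit\'e de {C}hebotarev.
\newblock {\em Publ. Math. IH\'ES}, 54, 1981.

\bibitem[Sil86]{Si86}
J.~H. Silverman.
\newblock Heights and elliptic curves.
\newblock In {\em Arithmetic geometry}, pages 253--265. Springer, 1986.

\bibitem[ST68]{ST68}
J.-P. Serre and J.~Tate.
\newblock Good reduction of abelian varieties.
\newblock {\em Ann. of Math. (2)}, 88:492--517, 1968.

\bibitem[Wan24]{Wang}
T.~Wang.
\newblock Distribution of supersingular primes for abelian surfaces.
\newblock arXiv:2402.12218, 2024.

\end{thebibliography}
\end{document}
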